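\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\title[Conical Singularities of Doubly-warped Ricci Flows]{The Dimension Threshold for Conical Singularities of Doubly-warped Ricci Flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $N^p$ be a closed Einstein manifold with positive Einstein constant and let $q\ge2$. We prove that a doubly-warped Ricci flow on $N^p\times S^{q+1}$ can form a singularity modeled on the Ricci-flat cone over $N^p\times S^q$ if and only if $p+q\ge9$. Existence was previously known for $q\ge10$. In the whole range $p+q\ge9$ we construct flows whose curvature blows up faster than any given power of $(T-t)^{-1}$, which converge to B\"ohm's Ricci-flat metric at the curvature scale, and whose scalar curvature stays bounded. Their blow-up rates are determined exactly. New rates appear when $p+q=9$ and when $(p,q)=(8,2)$.
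\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A Ricci flow on a closed manifold $M$ is a family of metrics satisfying $\partial_tg=-2Ric$. When its maximal existence time $T$ is finite, the curvature becomes unbounded as $t\nearrow T$ \cite{H95}. The singularity is of \emph{type I} if $(T-t)\sup_M|Rm|$ stays bounded and of \emph{type II} otherwise.

Type II singularities on spheres were found by Gu and Zhu \cite{GZ08}, and Angenent, Isenberg, and Knopf \cite{AIK15} produced examples with the rates $(T-t)^{-2+2/k}$. Stolarski \cite{St24} discovered much faster blow-up in the following setting. Let $p,q\ge2$ and $n=p+q$, and let $(N^p,g_N)$ be closed with $Ric_{g_N}=(p-1)g_N$. A \emph{doubly-warped} metric on $M=N\times S^{q+1}$ has the form
\[
g=ds^2+\phi(s)^2g_1+\psi(s)^2g_2,\qquad g_1=\tfrac{p-1}{n-1}g_N,\quad g_2=\tfrac{q-1}{n-1}g_{S^q},
\]
where $s$ is the distance from $\Sigma=N\times\{\text{north pole}\}$, $\phi$ is positive, and $\psi$ vanishes at the two poles. The choice $\phi=\psi=s$ is the Ricci-flat cone over $N\times S^q$. We say that a doubly-warped flow \emph{forms a conical singularity} at time $T$ if the warping functions of $g(t)/(T-t)$ converge to those of this cone in $C^2_{loc}(0,\infty)$ as $t\nearrow T$.

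The main theorem of \cite{St24} provides, for $q\ge10$ and any $k>1$, a conical singularity with $\limsup(T-t)^k\sup_M|Rm|>0$. That paper also predicts on formal grounds the precise rate, convergence to B\"ohm's Ricci-flat metric $g_B$ on $N\times\mathbb R^{q+1}$ \cite{B99}, and a type I bound for the scalar curvature. For $p=2$ and $q$ sufficiently large, a recent preprint of OpenAI \cite{O26} proves that some of these flows have bounded scalar curvature and obey two-sided power bounds for $|Rm|$.

We determine all pairs $(p,q)$ for which conical singularities exist, and give exact asymptotics for each such pair. For $n\ge9$, let $\gamma\le\gamma_+$ be the roots of $\gamma^2-(n-1)\gamma+2(n-1)=0$, so that
\[
\gamma=\tfrac12\Big(n-1-\sqrt{(n-1)(n-9)}\Big)\in(2,4].
\]
We call $(p,q)=(8,2)$ the \emph{fast case}, the pairs with $n=9$ other than $(6,3)$ the \emph{logarithmic case}, and all other pairs with $n\ge9$ the \emph{regular case}.

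\begin{thm}\label{main}
Let $p,q\ge2$ and let $N^p$ be as above.
\begin{enumerate}
\item If $p+q\le8$, then no doubly-warped Ricci flow on $N\times S^{q+1}$ forms a conical singularity.
\item If $p+q\ge9$, then for every integer $k>\gamma/2$ there is a doubly-warped Ricci flow $\{g_k(t)\}_{t\in[0,T)}$ on $N\times S^{q+1}$ that forms a conical singularity and satisfies, for some $c>0$,
\[
\sup_M|Rm|=(c+o(1))\cdot\begin{cases}
(T-t)^{-2k/\gamma}&\text{(regular case)},\\
(T-t)^{-k/2}\,|\log(T-t)|^{\frac{k}{2k-4}}&\text{(logarithmic case)},\\
(T-t)^{-2(k+1)/5}&\text{(fast case)}
\end{cases}
\]
as $t\nearrow T$. The singularity is local, in that $|Rm|\le Cs^{-2}$. If $\lambda(t)$ is the value of $\phi$ on $\Sigma$, then $\lambda(t)^{-2}g_k(t)$, based on $\Sigma$, converges smoothly to $g_B$.
\end{enumerate}
\end{thm}

Thus, among doubly-warped flows, the conclusion of Stolarski's theorem holds exactly when $p+q\ge9$. We do not claim that part (1) holds without symmetry, or that the rates in part (2) are the only possible ones.

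The threshold is the stability threshold of the cone; for $p+q\le8$ the metric $g_B$ has infinitely many unstable modes \cite{AK25}. It plays the role of the Joseph--Lundgren exponent for the semilinear heat equation. There, radial type II blow-up occurs above that exponent \cite{HV94}, occurs with logarithmic corrections at it \cite{Se18}, and is excluded in the supercritical range below it \cite{MM04}. The analogous construction for mean curvature flow is due to Vel\'azquez \cite{V94}. The exceptional pairs $(8,2)$ and $(6,3)$ are among the integrable cases of the Ricci-flat equations found by Dancer and Wang \cite{DW99}.

We also control the scalar curvature $R$.

\begin{thm}\label{scalarThm}
The flows $g_k$ can be chosen so that $(T-t)\sup_M|R|\to0$. Moreover, $R$ is uniformly bounded if $k>\gamma$, and in particular if $k\ge5$.
\end{thm}

B.~Wang \cite{W12} proved that a singularity with bounded scalar curvature must satisfy $\limsup(T-t)^2\sup_M|Rm|>0$. The flow $g_4$ on $S^8\times S^3$ has bounded scalar curvature and $(T-t)^2\sup_M|Rm|\to c\in(0,\infty)$, so his rate is attained.

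The proof of part (2) is a shooting argument in the tradition of \cite{HV94,V94,St24}, but it replaces the inner barriers of \cite{St24}, which require $q\ge10$, by estimates for the Ricci tensor. A small Ricci tensor forces each time slice to be close to a rescaling of $g_B$, by an ODE argument. The Ricci tensor is in turn controlled by blow-up and Liouville theorems, a scheme borrowed from \cite{BK17,St23}. Stability of $g_B$ is never assumed. The idea of bounding $R$ by a radial supersolution, once $|Ric|$ is bounded by a power of a warping function, appears in \cite{O26}.

The paper is organized as follows. Section \ref{Setup} records the equations and the properties of $g_B$. Section \ref{Box} sets up the topological argument and deduces part (2) of theorem \ref{main} from a priori estimates, which occupy sections \ref{Pointwise}, \ref{Coeff}, and \ref{Inner}. Section \ref{Scalar} proves theorem \ref{scalarThm}, and section \ref{Low} proves part (1) of theorem \ref{main}. Appendix \ref{Facts} contains the analysis of $g_B$, and appendix \ref{Constants} lists the constants in the order in which they are chosen.

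\section{Setup and Preliminaries}\label{Setup}

\subsection{Coordinate Systems and Evolution Equations}
The equations for $\phi,\psi$ do not depend on $N$, and changing $N$ changes $Rm$ only by $\phi^{-2}$ times a fixed tensor on $N$. We therefore take $N=S^p$. All tensors are invariant under $O(p+1)\times O(q+1)$. We identify a symmetric 2-tensor $h$ with its eigenvalues $(h_0,h_1,h_2)$ on $\partial_s$, $TS^p$, $TS^q$. Set
\[
a=\log\phi,\quad b=\log\psi,\quad w=a-b,\quad J=\phi^p\psi^q,\quad H=pa_s+qb_s.
\]
Both $g_1$ and $g_2$ have Einstein constant $n-1$. The Ricci eigenvalues are therefore $R_0=-p\phi_{ss}/\phi-q\psi_{ss}/\psi$ and
\begin{equation}\label{ric}
R_1=(n-1)e^{-2a}-a_{ss}-Ha_s,\qquad R_2=(n-1)e^{-2b}-b_{ss}-Hb_s.
\end{equation}
Since $(\dv h)(\partial_s)=\partial_sh_0+pa_s(h_0-h_1)+qb_s(h_0-h_2)$, the identity $\dv h=\frac12d\tr h$ takes the form
\begin{equation}\label{bianchi}
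\partial_s\Big(J^{1+\frac1n}\big(h_0-\tfrac12\tr h\big)\Big)=-J^{1+\frac1n}\Big(\tfrac{n-1}{2n}H\tr h+\tfrac{pq}nw_s(h_2-h_1)\Big).
\end{equation}

We use $\phi$ as the radial function and write
\[
r=\phi,\qquad z=\phi_s^2,\qquad\lambda=\phi|_\Sigma,\qquad f=R_2-R_1,\qquad\Box=\partial_t-\Delta.
\]
Under Ricci flow $a_t=-R_1$, $b_t=-R_2$, and $w_t=f$. By (\ref{ric}),
\begin{align}
\Box u(r,t)&=u_t-zu_{rr}-(n-1+z)r^{-1}u_r,\label{box}\\
\Box w&=(n-1)r^{-2}(e^{2w}-1),\label{weq}\\
\Box f&=2(n-1)r^{-2}\big(f+(e^{2w}-1)R_2\big)+2\langle Ric,\nabla^2w\rangle,\label{feq}
\end{align}
where (\ref{feq}) is the time derivative of (\ref{weq}). We often regard (\ref{weq}) as a linear equation for $w$ with potential $(n-1)r^{-2}(e^{2w}-1)/w$.

Where $r_s>0$, write $w=W(r,t)$ and $x=\log r$. Then
\begin{equation}\label{side}
zW_{xx}+(n-1)(W_x+e^{2W}-1)=r^2W_t=r^2(f+R_1W_x).
\end{equation}
Let $|W|_2=|W|+|W_x|+|W_{xx}|$. From now until section \ref{Low} we assume $n\ge9$. Where $W$ is bounded, the function $v=r^\gamma W$ satisfies
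\begin{equation}\label{veq}
v_t=v_{rr}+\frac{D-1}rv_r+O\big(r^{-2}(|z-1|+|W|)\,|v|_2\big),\qquad D=n+1-2\gamma.
\end{equation}
Note that $D=2$ if $n=9$, and $D\ge5$ if $n\ge10$.

We write $A\lesssim B$ for $A\le CB$, and $A\sim B$ for $A\lesssim B\lesssim A$. The function $\zeta$ is a smooth cutoff equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.

\subsection{B\"ohm's Metric}
By \cite{B99} (see also \cite[Section 2.2]{St24}), there is a complete doubly-warped Ricci-flat metric $g_B$ on $S^p\times\mathbb R^{q+1}$ with $\lambda=1$ that is asymptotic to the cone: $\phi/s$, $\psi/s$, $\phi_s$, and $\psi_s$ tend to $1$ as $s\to\infty$. By (\ref{ric}), $Ja_s$ and $Jb_s$ are increasing, so $\phi_s,\psi_s>0$ for $s>0$. A subscript $B$ refers to $g_B$ and a subscript $\lambda$ to $\lambda^2g_B$. For example, $v_\lambda(r)=\lambda^\gamma v_B(r/\lambda)$. All expansions at infinity on $g_B$ may be differentiated.

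\begin{prop}\label{bohm}
There are $c_*\ne0$, $c_{**}\in\mathbb R$, and $\epsilon>0$ such that, as $r\to\infty$,
\[
v_B(r)=\begin{cases}c_*+O(r^{-\epsilon})&\text{(regular case)},\\c_*\log r+c_{**}+O(r^{-\epsilon})&\text{(logarithmic case)},\\c_*r^{-3}+O(r^{-3-\epsilon})&\text{(fast case)},\end{cases}
\]
and $z_B=1+O(|W_B|)$. Also $z_B\le(n-1)/2$ everywhere.
\end{prop}

Let $L=\Delta+2Rm$ be the Lichnerowicz Laplacian of $g_B$. On trace-free, divergence-free tensors, the linearization of $Ric$ is $-\frac12L$. Let $F$ be the radial function with $F_s=(n+1)J^{-1}\int_0^sJ$, so that $\Delta F=n+1$, and put $K=g_B-\nabla^2F$. Then $K$ is trace-free and divergence-free, $LK=0$, $K_1=1$ on $\Sigma$, and $K_2-K_1=F_sw_s$.

\begin{prop}\label{linear}
Consider $L$ on invariant trace-free tensors.
\begin{enumerate}
\item Its positive $L^2$ spectrum consists of finitely many eigenvalues $\theta_1,\dots,\theta_{j_*}$, with $j_*\ge0$. The corresponding orthonormal eigentensors $\chi_j$ are divergence-free and decay exponentially.
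\item Suppose that $h_t=Lh$ for $t\le0$, that $|h|\lesssim r^{-\gamma-\delta}$ for some $\delta>0$, and that $h(t)\perp\chi_j$ for all $j$ and $t$. Then $h=cK$ for a constant $c$, and $c=0$ except possibly in the fast case.
\item In the fast case $K=O(r^{-6})$, and there is a trace-free, divergence-free tensor $U=O(r^{-3})$ with $U_1-U_2=2r^{-3}+O(r^{-7/2})$ and $-\frac12LU=c_\dagger K$, where $c_\dagger\ne0$.
\end{enumerate}
\end{prop}

Both propositions are proved in appendix \ref{Facts}. To compare an arbitrary doubly-warped metric with $\lambda^2g_B$, where $\lambda=\phi|_\Sigma$, define
\[
X(s)=\big(a-a_\lambda,\ b-b_\lambda,\ s(a-a_\lambda)_s,\ s(b-b_\lambda)_s\big).
\]
Smoothness at $\Sigma$ gives $X=O(s^2)$ as $s\to0$.

\begin{lem}\label{ode}
On any interval $[0,s_1]$ on which $|X|\le1$ and $\int_0^{s_1}|X|\,ds/s\le1$,
\[
|X(s)|\lesssim\int_0^ss'|Ric|\,ds',
\]
and the sectional curvatures differ from those of $\lambda^2g_B$ by $O(s^{-2}|X|+|Ric|)$.
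\end{lem}

\begin{proof}
By (\ref{ric}), $s(sa_s)_s=sa_s+(n-1)s^2e^{-2a}-sH\cdot sa_s-s^2R_1$, and likewise for $b$. Subtracting the equations for $\lambda^2g_B$ gives
\begin{equation}\label{Xeq}
sX_s=\mathcal A(s/\lambda)X+O(|X|^2)-s^2(0,0,R_1,R_2).
\end{equation}
The matrix $\mathcal A(0)$ has eigenvalues $0,1-q,-1,2-2q$, and $\mathcal A(s)=\mathcal A(0)+O(s^2)$. The matrix $\mathcal A(\infty)$ is the linearization at the cone and has eigenvalues $-1,2-2n,-\gamma,-\gamma_+$. Hence $g_B$ approaches the cone, and $\mathcal A$ approaches $\mathcal A(\infty)$, at the rate $O(1/s)$. It follows that the propagator of $sX_s=\mathcal AX$ from $s'$ to $s$ is bounded uniformly in $0<s'\le s$. Variation of constants and Gronwall's inequality give the first claim. The second follows from (\ref{Xeq}) and the formulas
\[
-a_{ss}-a_s^2,\quad-b_{ss}-b_s^2,\quad-a_sb_s,\quad\tfrac{n-1}{p-1}e^{-2a}-a_s^2,\quad\tfrac{n-1}{q-1}e^{-2b}-b_s^2
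\]
for the sectional curvatures.
\end{proof}

\section{The Initial Data and the Topological Argument}\label{Box}

Fix an integer $k>\gamma/2$. We translate time so that the singularity is to occur at $t=0$, and start the flow at $t_0=-e^{-\tau_0}$. Set
\[
\tau=-\log|t|,\qquad y=r/\sqrt{|t|},\qquad\mu=\lambda/\sqrt{|t|}.
\]
A dot denotes $d/d\tau$. In the variables $(y,\tau)$, the linear part of (\ref{veq}) is $v_\tau=\mathcal Dv$, where $\mathcal D=\partial_y^2+(\frac{D-1}y-\frac y2)\partial_y$. Let $\|\cdot\|$ be the norm of $L^2(y^{D-1}e^{-y^2/4}dy)$. This space has an orthogonal basis of Laguerre polynomials $\varphi_j$ in $y^2/4$ with $\mathcal D\varphi_j=-j\varphi_j$, which we normalize by $\varphi_j(0)=1$. If $D=2$ then $\|\varphi_j\|^2=2$.

We look for a flow with $v\approx\pm|t|^k\varphi_k(y)$ at parabolic scales and with a copy of $g_B$ at scale $\lambda\approx|t|^\beta$. Here $\beta=(k+1)/5$ and $\iota=1$ in the fast case, while $\beta=k/\gamma$ and $\iota=0$ otherwise. Since $\beta>1/2$, we can choose $\sigma$ and $m\ne0$ with
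\begin{equation}\label{expo}
1/\beta<\sigma<2,\qquad2\sigma-2<m<1/\beta,\qquad m<0\ \text{ if }\beta>1.
\end{equation}
Then
\begin{equation}\label{expo2}
2+\gamma-2k\le2/\beta-2<m.
\end{equation}
Indeed, the first inequality says $(k-2)(2k-\gamma)\ge0$ if $\iota=0$, and $(7-2k)(k+1)\le10$ if $\iota=1$. Put $\kappa=\frac1{20}\min(\beta-\frac12,1-\frac\sigma2)$.

The small constants $\delta\le\kappa/100$ and $\epsilon_0$ and the large constant $\Gamma\ge4$ depend only on $p,q,k$. Two further parameters $\Lambda$ and $\tau_0$ always satisfy $1\le\Lambda\le\log\tau_0$, and $\tau_0$ is large. \emph{Implicit constants, and the exponent $c>0$ in $e^{-c\tau}$ and $\tau^{-c}$, are independent of $\Lambda$ and $\tau_0$.}

\subsection{The Trapping Conditions}
Fix a doubly-warped metric $\bar g$ on $M\setminus\Sigma$ that equals the cone for $s\le3$. Let $\Omega\subset M$ be the closed neighborhood of $\Sigma$ where $s\le1$ for $\bar g$. Conditions on $r$ or $y$ always refer to points of $\Omega$.

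Let $y_*=e^{-\kappa\tau}$. Regard $v$ as a function of $(y,\tau)$ and define
\[
\hat v(y,\tau)=\zeta(4r)\,v\big(\max(y,y_*),\tau\big)=\sum_{j=0}^k\alpha_j(\tau)\varphi_j+\hat v^+,\qquad\alpha=\alpha_k,
\]
where $\hat v^+\perp\varphi_0,\dots,\varphi_k$. Set
\[
A=\lambda^\gamma v_B(1/\mu),\qquad\omega(r,t)=\frac{|\alpha|r^{-\gamma}y^{-\delta}+\iota(\lambda/r)^{11/2}}{|t|},\qquad\omega_0=\omega(\lambda,t).
\]
Write $Ric(s,t)$ for the eigenvalues of $Ric$ at distance $s$ from $\Sigma$, and let
\[
e_j(t)=\int\zeta(s/\tau)\,\langle Ric(\lambda s,t),\chi_j(s)\rangle\,dV_{g_B}.
\]
The quantities to be controlled by the choice of initial data are
\[
\Pi'=\tau^{1/4}\Big(\frac{\alpha_j}\alpha\Big)_{j<k},\qquad\Pi''=\frac\tau{\omega_0}(e_j)_{j\le j_*},\qquad\Pi'''=2\Big(\frac{(k+1)\lambda^5}{5c_\dagger\alpha|t|}-1\Big),
\]
where $\Pi'''$ is present only in the fast case. Let $\Pi=(\Pi',\Pi'',\Pi''')$, and let $|\Pi|$ be the largest of the Euclidean norms of its three blocks.

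\begin{definition}
A flow is \emph{trapped} on $[t_0,t_1]$ if throughout this interval
\begin{itemize}
\item[(B1)] $|Ric|\le\epsilon_0r^{-\sigma}$ on $\Omega$;
\item[(B2)] $|\log\lambda+\beta\tau|\le\delta\tau$, and $\frac12\le A/\alpha\le2$ if $\iota=0$;
\item[(B3)] $|f|\le\Lambda\omega$ for $y\le\Gamma$;
\item[(B4)] $\|\hat v^+\|\le\tau^{-1/4}|\alpha|$;
\item[(B5)] $|\Pi|\le1$.
\end{itemize}
\end{definition}

By lemma \ref{close} below, (B1) makes $r$ a coordinate on $\Omega\setminus\Sigma$. Together with the bound on $\lambda$, this ensures that $\hat v$ is defined. For a trapped flow, $|\alpha|$ is comparable to $\lambda^\gamma$, $\tau\lambda^4$, or $\lambda^5/|t|$ in the regular, logarithmic, or fast case respectively. For small $\delta$ it follows that
\begin{equation}\label{sizes}
\begin{gathered}
\big|\log|\alpha|+k\tau\big|\le6\delta\tau,\qquad\mu\le e^{-19\kappa\tau},\qquad1\lesssim|t|\omega_0\lesssim\tau\mu^{-\delta},\\
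\lambda^\sigma\omega_0+|t|(1+\lambda^{-m})\lesssim e^{-c\tau}.
\end{gathered}
\end{equation}
In the fast case $|t|\omega_0\sim1$. In all cases $r^{\gamma+\delta}\omega$ is nonincreasing in $r$ and $r^{11/2}\omega$ is nondecreasing.

\subsection{Construction of Initial Data}
Let $\xi=(\xi',\xi'',\xi''')$ range over the ball $|\xi|\le3/2$ in the space where $\Pi$ takes values. Let $\bar\alpha=\pm e^{-k\tau_0}$ have the sign of $c_*$ if $\iota=0$, and of $c_\dagger$ if $\iota=1$. Put
\[
P=\bar\alpha\Big(\varphi_k+\tau_0^{-1/4}\sum_{j<k}\xi_j'\varphi_j\Big).
\]
Define $\bar\lambda\ll\sqrt{|t_0|}$ by
\[
\begin{cases}\bar\lambda^\gamma v_B(\sqrt{|t_0|}/\bar\lambda)=P(0)&\text{if }\iota=0,\\(k+1)\bar\lambda^5=5c_\dagger\bar\alpha|t_0|(1+\xi'''/2)&\text{if }\iota=1.\end{cases}
\]
Let $\bar\omega$ be the value of $\omega_0$ formed from $\bar\alpha,\bar\lambda,t_0$. On $S^p\times\mathbb R^{q+1}$ put $\rho=\bar\lambda\phi_B$, $\bar y=\rho/\sqrt{|t_0|}$, and
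\[
g'=\bar\lambda^2\Big(g_B+\iota P(0)\bar\lambda^{-3}U-2\bar\lambda^2\bar\omega\tau_0^{-1}\sum_j\xi_j''\theta_j^{-1}\chi_j\Big).
\]
Let $g''$ be obtained from $g'$ by multiplying $\psi$ by
\[
\exp\big[-(1-\zeta(\tau_0\bar y))\,\rho^{-\gamma}\,(P(\bar y)-P(0))\big].
\]
Finally, identify $\rho$ with the radial coordinate of the cone and set
\[
g_\xi=\zeta(\bar y/\tau_0)\,g''+(1-\zeta(\bar y/\tau_0))\,\bar g.
\]
We regard $g_\xi$ as a continuous family of smooth doubly-warped metrics on $M$, equal to $\bar g$ outside a small neighborhood of $\Sigma$. Until section \ref{Low}, all flows start from some $g_\xi$ at time $t_0$.

\begin{lem}\label{init}
At $t=t_0$ the following hold, for each $j\ge0$.
\begin{enumerate}
\item $\alpha=\bar\alpha(1+o(1))$ and $\Pi=\xi+o(1)$ as $\tau_0\to\infty$. Conditions (B1)--(B4) hold if $\Lambda$ is large.
\item On $\Omega$, $|\nabla^jRm|\lesssim r^{-2-j}$, $|Ric|\lesssim e^{-c\tau_0}r^{-\sigma}$, and $|R|\lesssim1+r^{-m}$.
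\item For $y\le4\Gamma$, $r^j|\nabla^jRic|\lesssim\omega$. For bounded $r/\lambda$, $Ric=\iota c_\dagger\alpha\lambda^{-5}K+o(\omega_0)$.
\item For fixed $y_0>0$ and $y\ge y_0$, $r^j|\nabla^jw|\le C(j,y_0)\,r^{2k-\gamma}$.
\end{enumerate}
\end{lem}

\begin{proof}
The perturbation of $g_B$ in $g'$ is trace-free, divergence-free, and of size $O(\bar\lambda^2\bar\omega(\bar\lambda/\rho)^3)$, and $\bar\lambda^2\bar\omega\lesssim e^{-c\tau_0}$. Hence $\lambda/\bar\lambda$ and $r/\rho$ are $1+O(e^{-c\tau_0})$, and
\[
Ric_{g'}=\iota c_\dagger P(0)\bar\lambda^{-5}K+\bar\omega\tau_0^{-1}\sum_j\xi_j''\chi_j+O\big(\bar\lambda^2\bar\omega^2(\bar\lambda/\rho)^8\big).
\]
Since $K\perp\chi_j$, this gives $\Pi''=\xi''+o(1)$. Only the error term contributes to the scalar curvature of $g'$. It is $O(1+r^{-m})$ because $\bar\lambda^2\bar\omega^2\le\bar\lambda^{2-2\sigma}\le\bar\lambda^{-m}$.

The passage from $g'$ to $g_\xi$ affects the Ricci tensor inside $\Omega$ as follows. It vanishes for $\bar y\ge2\tau_0$ and is unchanged for $\bar y\le1/\tau_0$. In between, proposition \ref{bohm} shows that $g_\xi-g'$ has scale-invariant size $O(|\bar\alpha|\rho^{-\gamma}(\bar y^2+\bar y^{2k}))$ with all derivatives. For $y\le4\Gamma$ this changes $Ric$ by $O(\omega)$. In the whole intermediate region $|Ric|\lesssim\tau_0^Cr^{2k-\gamma-2}\lesssim r^{-m}$, by (\ref{expo2}). Parts (2)--(4) follow.

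For $y_*\le y\le\tau_0$, the construction and proposition \ref{bohm} give
\[
v=P(y)+O\big(|\bar\alpha|(1+|\log y|)/\tau_0\big).
\]
Thus $\|\hat v-P\|\lesssim|\bar\alpha|/\tau_0$, which gives the rest of (1).
\end{proof}

\subsection{The Degree Argument}
The next proposition collects the estimates of sections \ref{Pointwise}--\ref{Inner}.

\begin{prop}\label{apriori}
If $\Lambda$ is large, and $\tau_0$ is large depending on $\Lambda$, then every trapped flow satisfies (B1)--(B4) with strict inequalities. Moreover, whenever a block of $\Pi$ has norm $1$, that norm has positive time derivative.
\end{prop}

\begin{proof}[Proof of theorem \ref{main}, part (2)]
If $|\Pi(t_0)|\ge1$, let $t_\xi=t_0$. Otherwise let $t_\xi$ be the supremum of the $t_1<0$ such that the flow from $g_\xi$ exists and is trapped on $[t_0,t_1]$. Suppose that $t_\xi<0$ for every $\xi$.

By lemma \ref{close} and (B2), a trapped flow has bounded curvature up to $t_\xi$, so it continues past $t_\xi$. By proposition \ref{apriori}, $t_\xi$ is the first time at which $|\Pi|\ge1$, and $|\Pi|>1$ immediately afterwards. Continuous dependence on initial data then shows that $\xi\mapsto t_\xi$ is continuous. So $\xi\mapsto\Pi(t_\xi)$ is a continuous map without zeros on the ball $|\xi|\le3/2$. On the boundary it is close to the identity by lemma \ref{init}, and hence has degree $1$. This is a contradiction. Therefore some flow is trapped for all $t\in[t_0,0)$.

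For this flow, lemma \ref{close} gives $|Rm|\lesssim s^{-2}$. It also shows that $\lambda^{-2}g\to g_B$ and that $g/|t|$ converges to the cone, both locally smoothly, and that $\lambda^2\sup|Rm|\to\sup|Rm_{g_B}|>0$. It remains to determine $\lambda$.

In the regular and fast cases, lemma \ref{modes} shows that $e^{k\tau}\alpha$ has a nonzero limit. In the regular case, lemma \ref{match} gives $c_*\lambda^\gamma/\alpha\to1$, so $\lambda/|t|^{k/\gamma}$ has a positive limit. In the fast case, integrating (\ref{lamode}) from $t$ to $0$ shows that $\lambda^5/|t|^{k+1}$ has a positive limit.

In the logarithmic case, lemma \ref{match} gives $\log(1/\mu)=\frac{k-2}4\tau+O(\log\tau)$ and
\[
\alpha=c_*\lambda^4\,\tfrac{k-2}4\,\tau\,\big(1+O(\tau^{-c})\big).
\]
Lemma \ref{modes} then yields
\[
\frac{\dot\alpha}\alpha=-k-\frac2{(k-2)\tau}+O(\tau^{-1-c}).
\]
Hence $\alpha e^{k\tau}\tau^{2/(k-2)}$, and with it $\lambda^4e^{k\tau}\tau^{k/(k-2)}$, has a nonzero limit. These are the stated rates.
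\end{proof}

\section{Pointwise Estimates}\label{Pointwise}

In this section and the next two, we consider a trapped flow. Interior parabolic estimates are applied on backward neighborhoods of size comparable to $r$. When such a neighborhood reaches $t_0$, lemma \ref{init} supplies the bounds on the initial data.

\subsection{The Geometry of Time Slices}
We use two standard facts about closed Ricci flows. First, a curvature bound and a lower volume bound on an initial ball give a curvature bound on a smaller ball for a definite time, as long as the flow exists \cite[Theorem 10.3]{P02}, \cite{Lu10}. Second, Shi's local derivative estimates hold up to the initial time if the initial curvature derivatives are bounded \cite[Theorem 3.29]{MT07}. Since $g_\xi=\bar g$ away from $\Sigma$, all derivatives of curvature are uniformly bounded on a neighborhood of $\overline{M\setminus\Omega}$. In particular,
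\begin{equation}\label{bdry}
|Ric|+|w|+|r-1|\lesssim|t_0|\qquad\text{on }\partial\Omega.
\end{equation}

\begin{lem}\label{close}
If $\epsilon_0$ is small, then (B1) implies that on $\Omega$ we have $s+\lambda\sim r\le2$, $r_s>0$ for $s>0$, and
\[
|X|\lesssim\int_0^ss'|Ric|\,ds'\lesssim\epsilon_0s^2r^{-\sigma},\qquad z\le\frac{n-1}2+C\epsilon_0,\qquad|\nabla^jRm|\lesssim r^{-2-j}.
\]
For $r\ge2\lambda$ we have $z\sim1$ and, comparing at equal values of $r$,
\begin{gather*}
|z-z_\lambda|+|W-W_\lambda|+|(W-W_\lambda)_x|\lesssim|X|,\\
|z-1|+|W|_2\lesssim\eta:=\lambda/r+r^{2-\sigma}.
\end{gather*}
\end{lem}

\begin{proof}
Since $\Box r<0$, the maximum principle gives $r\le2$. As long as the hypotheses of lemma \ref{ode} hold, we have $r\sim s+\lambda$, and that lemma and (B1) give the bound for $X$. For small $\epsilon_0$ this bound strictly improves those hypotheses, so it holds on all of $\Omega$.

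Next, $r_s>0$ because $s\partial_sa_\lambda\gtrsim s^2/r^2$. The estimates for $z$ and $W$ follow from the bound on $X$, proposition \ref{bohm}, and (\ref{side}). Lemma \ref{ode} also gives $|Rm|\lesssim r^{-2}$. Since $|\nabla r|$ and $|\partial_tr^2|$ are bounded, Shi's estimates apply at scale $r$.
\end{proof}

\begin{lem}\label{scal}
On $\Omega$, $|R|\lesssim1+r^{-m}$. For $y\le\Gamma$,
\begin{equation}\label{ricin}
|Ric|\lesssim\Lambda\omega+1+r^{-m}\lesssim\Lambda\omega+e^{-c\tau}|t|^{-1}.
\end{equation}
\end{lem}

\begin{proof}
The function $u=(r^{-m}-3^{-m})/m$ is comparable to $1+r^{-m}$. By (\ref{box}), $\Box u=(n-1-mz)r^{-m-2}\gtrsim r^{-m-2}$, since $m<2$ and $\epsilon_0$ is small. On the other hand, $\Box R=2|Ric|^2\lesssim r^{-2\sigma}\lesssim r^{-m-2}$. The maximum principle, lemma \ref{init}, and (\ref{bdry}) give $|R|\lesssim u$.

We have $|H|+|w_s|\lesssim1/s$ and $J\sim r^ps^q$. For $s'\le s$, with $r'=r(s')$, it follows that $J(s')/J(s)\lesssim(r'/r)^{n-1}s'/s$. Integrating (\ref{bianchi}) with $h=Ric$ gives
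\[
|R_0-R/2|\lesssim\frac1s\int_0^s(r'/r)^{n-1}(|R|+|f|)\,ds'\lesssim\Lambda\omega+1+r^{-m}.
\]
The quantities $R$, $f$, and $R_0-R/2$ determine $Ric$ linearly, which proves the first inequality in (\ref{ricin}). The second is (\ref{sizes}).
\end{proof}

\subsection{The Inner-Parabolic Interface}
Let $\tilde v=v-v_\lambda$.

\begin{lem}\label{neck}
For $2\lambda\le r\le\Gamma\sqrt{|t|}$,
\begin{align}
|\tilde v|_2&\lesssim\Lambda|\alpha|y^{2-\delta}&&\text{if }\iota=0,\label{neck0}\\
|\tilde v|_2&\lesssim\Lambda|\alpha|,\quad|\tilde v_x|\lesssim\Lambda|\alpha|\big((\lambda/r)^{1/2}+y+r^{2-\sigma}\big)&&\text{if }\iota=1.\label{neck1}
\end{align}
In all cases,
\begin{equation}\label{couple}
|W|_2\lesssim\Lambda|t|\omega,\qquad|Ric|\,|W|_2\lesssim(\eta+e^{-c\tau})\Lambda\omega.
\end{equation}
\end{lem}

\begin{proof}
Since $\gamma>2$, lemma \ref{close} and (\ref{ricin}) give $|X|+r^2|Ric|\lesssim\Lambda\lambda^2\omega_0+y^2$. Proposition \ref{bohm} gives, in each of the three cases,
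\[
|W_\lambda|_2\lesssim|t|\omega\qquad\text{and}\qquad\lambda^2\omega_0|W_\lambda|_2\lesssim r^2\omega.
\]
Hence $(|z-z_\lambda|+r^2|Ric|)\,|W_\lambda|_2\lesssim\Lambda r^2\omega$. At a fixed time, subtract from (\ref{side}) the same equation for $\lambda^2g_B$ and divide by $z$. The result is
\begin{equation}\label{vt}
\tilde v_{xx}+(D-2)\tilde v_x=O(\eta)\big(|\tilde v|+|\tilde v_x|\big)+O(\Lambda r^{\gamma+2}\omega).
\end{equation}
At $r=2\lambda$, the bound on $X$ gives $|\tilde v|+|\tilde v_x|\lesssim\Lambda r^{\gamma+2}\omega$.

View (\ref{vt}) as a first order system for $(\tilde v,\tilde v_x)$. The propagator of the left side from $x'$ to $x\ge x'$ is $O(e^{(x-x')/2})$, and is $O(1)$ if $D>2$. Since $\int\eta\,dx\lesssim1$, the same holds when the $O(\eta)$ terms are included.

If $\iota=0$, the source is $O(\Lambda|\alpha|y^{2-\delta})$, and (\ref{neck0}) follows. If $\iota=1$, then $D=5$ and the source is $O(\Lambda|\alpha|(y+(\lambda/r)^{1/2}))$. Its integral in $x$ is $O(\Lambda|\alpha|)$, which bounds $|\tilde v|_2$. Inserting this bound into (\ref{vt}) and solving the first order equation for $\tilde v_x$ completes (\ref{neck1}).

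The first part of (\ref{couple}) follows by adding $W_\lambda$. For the second, multiply the two terms on the right of (\ref{ricin}) by $|W|_2\lesssim\eta$ and $|W|_2\lesssim\Lambda|t|\omega$ respectively.
\end{proof}

\subsection{Outer Region Estimates}

\begin{lem}\label{barrier}
If $\Gamma$ is large, the following holds for $u=|Ric|$ or $u=|w|$, all $l\in[-2,2k]$, and all $C_0>0$. If $u\le C_0r^l$ on the parabolic boundary of $\{y\ge\Gamma\}$, then $u\le2C_0r^l$ on $\{y\ge\Gamma\}$.
\end{lem}

\begin{proof}
By lemma \ref{close}, $\Box u\le Cr^{-2}u$ wherever $u>0$ in this region, with $C$ independent of $\Gamma$. The function $u_+=2r^l-\Gamma^2|t|r^{l-2}$ lies between $r^l$ and $2r^l$. By (\ref{box}) and $\Gamma^2|t|\le r^2$,
\[
(\Box-Cr^{-2})u_+\ge(\Gamma^2-C')r^{l-2}>0.
\]
The comparison principle completes the proof.
\end{proof}

\begin{lem}\label{outer}
On $\Omega$, $|Ric|\lesssim e^{-c\tau_0}r^{-\sigma}$, so (B1) is strict. For $y\ge y_*$ and $r\le1/2$,
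\begin{equation}\label{vbound}
|v|_2\lesssim e^{13\delta\tau}|\alpha|(1+y)^{2k}.
\end{equation}
The same bound holds for $|t|\,|v_t|$ at $y=y_*$.
\end{lem}

\begin{proof}
For $y\le\Gamma$, (\ref{ricin}) and (\ref{sizes}) give $r^\sigma|Ric|\lesssim\Lambda\lambda^\sigma\omega_0+r^\sigma+r^{\sigma-m}\lesssim e^{-c\tau}$. Lemma \ref{barrier}, with lemma \ref{init} and (\ref{bdry}), extends the bound to $\Omega$.

For $y_*\le y\le\Gamma$ we have $|t|r^\gamma\omega\lesssim|\alpha|(y^{-\delta}+\mu^{1/2}y^{-5/2})\lesssim e^{\delta\tau}|\alpha|$. The claims about $v$ in this range therefore follow from (\ref{couple}), (\ref{side}), and (B3).

For $1\le y\le\Gamma$, (\ref{couple}) and (\ref{sizes}) give $|w|\lesssim r^{2k-\gamma-14\delta}$. By lemma \ref{barrier} this holds for all $y\ge1$. Interior estimates for the linear equation (\ref{weq}) give $|v|_2\lesssim r^{2k-14\delta}$ for $y\ge\Gamma$ and $r\le1/2$. With (\ref{sizes}), this implies (\ref{vbound}).
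\end{proof}

\section{Coefficient Estimates}\label{Coeff}

\begin{lem}\label{modes}
For $j\le k$ we have $\dot\alpha_j=-j\alpha_j+O(|\alpha|/\tau)$. More precisely,
\[
\dot\alpha+k\alpha=O(e^{-c\tau}|\alpha|)-\begin{cases}\frac12c_*\lambda^4&\text{in the logarithmic case},\\0&\text{otherwise}.\end{cases}
\]
Moreover $\|\hat v^+\|\lesssim\tau^{-1/2}|\alpha|$, so (B4) is strict.
\end{lem}

\begin{proof}
Multiply (\ref{veq}) by a test function $\varphi$ and integrate by parts over $y>y_*$. This gives
\begin{equation}\label{weak}
\langle\hat v_\tau,\varphi\rangle=-\langle\hat v_y,\varphi_y\rangle-\Phi\varphi(y_*)+\langle\mathcal E,\varphi\rangle,\qquad\Phi=y_*^{D-2}e^{-y_*^2/4}v_x(y_*).
\end{equation}
The error $\mathcal E$ has three parts.
\begin{itemize}
\item On $y>y_*$ there is a term $O(y^{-2}\eta|v|_2)$, and $y^{-2}\eta\lesssim e^{-16\kappa\tau}$ there.
\item On $y<y_*$, a set of measure $O(y_*^2)$, it equals $\frac d{d\tau}[v(y_*,\tau)]=|t|v_t-(\frac12+\kappa)v_x$.
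\item The terms from $\zeta(4r)$ are supported in $y\ge e^{\tau/2}/4$, where the Gaussian weight is doubly exponentially small.
\end{itemize}
By lemma \ref{outer} and $\delta\le\kappa/100$, it follows that $\|\mathcal E\|\lesssim e^{-c\tau}|\alpha|$.

If $D\ge5$, the Cauchy--Schwarz inequality gives $|\varphi(y_*)|\lesssim y_*^{1-D/2}(\|\varphi\|+\|\varphi_y\|)$, and (\ref{vbound}) gives $|\Phi|y_*^{1-D/2}\lesssim e^{-c\tau}|\alpha|$. If $D=2$, then $|\varphi(y_*)|\lesssim\tau^{1/2}(\|\varphi\|+\|\varphi_y\|)$. By (\ref{neck0}) and proposition \ref{bohm}, $\Phi=O(e^{-c\tau}|\alpha|)$ when $(p,q)=(6,3)$, while in the logarithmic case
\[
\Phi=c_*\lambda^4+O(e^{-c\tau}|\alpha|)=O(|\alpha|/\tau).
\]
Taking $\varphi=\varphi_j$ in (\ref{weak}) proves the claims about $\dot\alpha_j$.

Now take $\varphi=\hat v^+$ and use $\|\hat v^+_y\|^2\ge(k+1)\|\hat v^+\|^2$. In all cases,
\[
\frac d{d\tau}\|\hat v^+\|^2\le-2\|\hat v^+_y\|^2+C\tau^{-1/2}|\alpha|\,\|\hat v^+_y\|\le-(2k+1)\|\hat v^+\|^2+C\alpha^2/\tau.
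\]
Thus $u=\|\hat v^+\|^2/\alpha^2$ satisfies $\dot u\le-u/2+C/\tau$. The proof of lemma \ref{init} gives $u(\tau_0)\lesssim\tau_0^{-2}$, so $u\lesssim1/\tau$.
\end{proof}

\begin{lem}\label{match}
At each time there is $y_1\sim\tau^{-1/(4D)}$ with $v(y_1,\tau)=\alpha(1+O(\tau^{-c}))$. If $\iota=0$, then $A=\alpha(1+O(\tau^{-c}))$. In all cases $\log\lambda=-\beta\tau+O(\log\tau)$. In particular, (B2) is strict.
\end{lem}

\begin{proof}
By (B4) and (B5), $\|\hat v-\alpha\varphi_k\|\lesssim\tau^{-1/4}|\alpha|$. The interval $[\tau^{-1/(4D)},2\tau^{-1/(4D)}]$ has measure comparable to $\tau^{-1/4}$. It therefore contains a point $y_1$ where $|v-\alpha\varphi_k|\lesssim\tau^{-1/8}|\alpha|$, and $\varphi_k(y_1)=1+O(y_1^2)$.

If $\iota=0$, then (\ref{neck0}) and proposition \ref{bohm} give $v(y_1)=A+O(|\alpha|(\Lambda y_1+\tau^{-1}\log\tau))$, which proves the second claim. Finally, lemma \ref{modes} gives $\log|\alpha|=-k\tau+O(\log\tau)$. The last claim follows from the comparison of $|\alpha|$ with $\lambda$ stated before (\ref{sizes}).
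\end{proof}

\begin{lem}\label{parab}
For each $y_0>0$ there is $C(y_0)$, independent of $\Lambda$, such that $|f|\le C(y_0)\,\omega$ on $y_0\le y\le\Gamma$ once $\tau_0$ is large.
\end{lem}

\begin{proof}
We have $\|\hat v\|\lesssim|\alpha|$, and $\alpha$ changes by a bounded factor on $\tau$-intervals of unit length. Interior $L^2$ to $C^\infty$ estimates for the linear equation (\ref{weq}) give $|f|=|w_t|\le C(y_0)|\alpha|\,|t|^{-1-\gamma/2}$.
\end{proof}

\section{Inner Region Estimates}\label{Inner}

In this section $o(1)$ denotes a quantity that tends to $0$ as $\tau\to\infty$, uniformly over all trapped flows and all admissible $\Lambda$ and $\tau_0$. Tensors on $g_B$ are evaluated at $s/\lambda$. By (B1) and lemma \ref{modes},
\begin{equation}\label{slow}
\lambda^2\big(|\partial_t\log\lambda|+|\partial_t\log\omega_0|+|\partial_t\tau|\big)\lesssim e^{-c\tau}.
\end{equation}

\subsection{The Curvature Scale}

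\begin{lem}\label{unstable}
For $j\le j_*$, $\ \lambda^2\frac d{dt}\Pi_j''=\theta_j\Pi''_j+O(e^{-c\tau})$.
\end{lem}

\begin{proof}
The eigenvalues of $Ric$ evolve by the operator $\Delta+2Rm$ of $g(t)$. This has the form $\partial_s^2+H\partial_s$ plus a matrix that is linear in $a_s^2$, $b_s^2$, and the sectional curvatures.

Put $h(s,t)=Ric(\lambda s,t)$ for $s\le2\tau$. By (\ref{ricin}) and interior estimates, $|h|+|h_s|\lesssim\Lambda\omega_0$. By lemmas \ref{ode} and \ref{close}, the rescaled coefficients of the operator differ from those of $L$ by $O(\tau^C\lambda^{2-\sigma})$. By (B1), the drift caused by the time dependence of distances and of $\lambda$ obeys the same bound. Hence $\lambda^2h_t=Lh+O(e^{-c\tau}\omega_0)$.

Integrate against $\zeta(s/\tau)\chi_j$ and use the exponential decay of $\chi_j$. This gives $\lambda^2\frac d{dt}e_j=\theta_je_j+O(e^{-c\tau}\omega_0)$, and (\ref{slow}) completes the proof.
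\end{proof}

\begin{lem}\label{core}
Where $r/\lambda$ is bounded, $Ric=\iota c_\dagger\alpha\lambda^{-5}K+o(1)\Lambda\omega_0$.
\end{lem}

\begin{proof}
Take any sequence of trapped flows and times $t_i\to0$. It suffices to prove the claim along a subsequence. Rescale parabolically by $\lambda(t_i)$ about $t_i$. By lemma \ref{close} and (B1), the rescaled flows converge to the static flow $g_B$.

Divide the eigenvalues of $Ric$ by $\Lambda\omega_0(t_i)$. By lemma \ref{scal}, (\ref{slow}), and interior estimates, a subsequence converges to a trace-free solution of $h_t=Lh$ with $|h|\lesssim r^{-\gamma-\delta}$. Since $|e_j|\le\omega_0/\tau$, dominated convergence gives $h(t)\perp\chi_j$. If the rescaled initial times stay bounded, then by lemma \ref{init} the initial value of $h$ is a multiple of $\iota K$, and we extend $h$ to earlier times by that value. Proposition \ref{linear} now gives $h=c'K$, with $c'=0$ if $\iota=0$.

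It remains to identify $c'$ in the fast case. Work at time $t_i$, in units where $\lambda=1$. There $Ric=\epsilon_i(c'K+o(1))$ locally, where $\epsilon_i=\Lambda\lambda^2\omega_0\to0$. The metrics $g_B+\epsilon_i(c'/c_\dagger)U$, rescaled so that $\lambda=1$, have Ricci tensors of the same form. By variation of constants in (\ref{Xeq}), $X/\epsilon_i$ has the same limit for both sequences of metrics. Their functions $W$ therefore differ by $o(\epsilon_i)$ on compact subsets of $\{r>1\}$.

Since $W_B=O(r^{-6})$, the expansion of $U$ shows that, for each fixed $\Upsilon\ge2$ and in the original units,
\[
\tilde v|_{r=\Upsilon\lambda}=\Lambda\lambda^5\omega_0\big(c'/c_\dagger+O(\Upsilon^{-1/2})+o(1)\big).
\]
On the other hand, integrate the bound for $\tilde v_x$ in (\ref{neck1}) from $r=\Upsilon\lambda$ to the point $y_1$ of lemma \ref{match}. At that point $|v_\lambda|\lesssim|\alpha|\mu y_1^{-3}$. This gives
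\[
\tilde v|_{r=\Upsilon\lambda}=\alpha+\Lambda|\alpha|\big(O(\Upsilon^{-1/2})+o(1)\big).
\]
Recall that $\lambda^5\omega_0\sim|\alpha|$. Letting $i\to\infty$ and then $\Upsilon\to\infty$ yields $c'=\lim c_\dagger\alpha/(\Lambda\lambda^5\omega_0)$, as claimed.
\end{proof}

On $\Sigma$ we have $\partial_t\log\lambda=-R_1$ and $K_1=1$. In the fast case, for fixed $\Lambda$, lemma \ref{core} therefore gives
\begin{equation}\label{lamode}
\frac d{dt}\lambda^5=-5c_\dagger\alpha\,(1+o(1)).
\end{equation}

\subsection{Intermediate Scales}

\begin{lem}\label{improve}
If $\Lambda$ is large enough, then $|f|\le\frac12\Lambda\omega$ for $y\le\Gamma$.
\end{lem}

\begin{proof}
Otherwise there are trapped flows with $\Lambda=\Lambda_i\to\infty$, hence $\tau_0\to\infty$, and points $(r_i,t_i)$ at which $|f|\ge\frac12\Lambda\omega_i$, where $\omega_i=\omega(r_i,t_i)$. By lemma \ref{parab}, $r_i^2/|t_i|\to0$. By lemma \ref{core}, $r_i/\lambda(t_i)\to\infty$. Define
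\[
V_i(r,t)=\frac{r^\gamma f(r_ir,\,t_i+r_i^2t)}{\Lambda\omega_i}.
\]
On bounded intervals of the new time, $\alpha$ changes by a factor $1+o(1)$, and so $\lambda$ changes by a bounded factor. By (B3), (\ref{feq}), (\ref{couple}), and interior estimates, a subsequence converges locally uniformly in $r>0$ to a function $V$ with
\[
V_t=V_{rr}+\frac{D-1}rV_r,\qquad|V|\lesssim r^{-\delta}+\iota r^{-5/2},\qquad|V(1,0)|\ge\tfrac12.
\]
If the rescaled initial times stay bounded, then $V$ vanishes initially by lemma \ref{init}, and we extend it by zero. So we may assume that $V$ is defined for all $t\le0$.

Fix $\epsilon>0$ and let $\bar V(r,t)=\int_{t-\epsilon}^tV(r,t')\,dt'$. We claim that
\begin{equation}\label{noflux}
r^{D-1}\bar V_r\to0\qquad\text{as }r\to0,\text{ uniformly in }t.
\end{equation}
If $D\ge5$, this follows from the interior estimate $r|V_r|\lesssim r^{-5/2}$ for $r\le1$.

Suppose $D=2$, so that $\gamma=4$ and $\iota=0$. By (\ref{side}) and (\ref{couple}), $W_t=f+o(1)\Lambda\omega_i$ in the region under consideration. Hence
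\[
\bar V(r,t)=\lim_{i\to\infty}\frac{v(r_ir,t_i'')-v(r_ir,t_i')}{\Lambda r_i^6\omega_i},
\]
where $t_i'$ and $t_i''$ correspond to $t-\epsilon$ and $t$, and are replaced by $t_0$ if they precede it. By (\ref{neck0}), the contribution of $\tilde v$ to this quotient is $O(r^{2-\delta})$. The contribution of $v_\lambda$ to the numerator is
\[
\int_{\lambda(t_i')}^{\lambda(t_i'')}l^3\,\big(4v_B-\partial_xv_B\big)(r_ir/l)\,dl.
\]
By proposition \ref{bohm}, the integrand has one sign, and it changes by a factor $1+o(1)$ when a fixed $r$ is replaced by $1$. Since $\bar V(1,t)$ is finite, it follows that $\bar V(\cdot,t)$ is bounded on $(0,1]$. Also $(r\bar V_r)_r=r\bar V_t=O(r^{1-\delta})$. So $r\bar V_r$ has a limit as $r\to0$, and boundedness forces this limit to vanish. Thus $r\bar V_r=O(r^{2-\delta})$, which proves (\ref{noflux}).

For $t_*>0$, let $G=(t_*-t)^{-D/2}e^{-r^2/4(t_*-t)}$. By (\ref{noflux}), the integral $\int_0^\infty\bar VG\,r^{D-1}dr$ is independent of $t\le0$. By the bound on $V$, it tends to $0$ as $t\to-\infty$. Hence it vanishes at $t=0$ for every $t_*$, and uniqueness of the Laplace transform gives $\bar V(\cdot,0)=0$. Dividing by $\epsilon$ and letting $\epsilon\to0$ gives $V(1,0)=0$, a contradiction.
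\end{proof}

\begin{proof}[Proof of proposition \ref{apriori}]
Conditions (B1)--(B4) are strict by lemmas \ref{outer}, \ref{match}, \ref{improve}, and \ref{modes} respectively. Lemma \ref{modes} gives $\dot\Pi_j'=(k-j)\Pi_j'+O(\tau^{-3/4})$. Lemma \ref{unstable} treats $\Pi''$. In the fast case, lemma \ref{modes} and (\ref{lamode}) give $\dot\Pi'''=(k+1)\Pi'''+o(1)$. So for large $\tau_0$, the norm of each block has positive derivative whenever it equals $1$.
\end{proof}

\section{Scalar Curvature Behavior}\label{Scalar}

\begin{proof}[Proof of theorem \ref{scalarThm}]
The curvature is bounded outside $\Omega$, and $|R|\lesssim1+r^{-m}$ on $\Omega$ by lemma \ref{scal}. By (\ref{sizes}), $|t|\sup_M|R|\to0$. If $\beta>1$, then $m<0$ and $R$ is bounded. This covers every $k>\gamma$ except $k=4$ in the fast case.

In that case $\beta=1$, and we choose $\sigma=11/10$ and $m=1/4$ in (\ref{expo}). Constants may now depend on the flow. We have $|\alpha|\sim|t|^4$ and $\lambda\sim|t|$, so (\ref{ricin}) gives
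\[
|Ric|\lesssim r^{-1/4}+|t|^{-1}(|t|/r)^{11/2}\qquad\text{for }y\le\Gamma.
\]
The second term is bounded at $y=\Gamma$, so lemma \ref{barrier} gives $|Ric|\lesssim r^{-1/4}$ for $y\ge\Gamma$. Since $r\gtrsim|t|$, we conclude that $|Ric|^2\lesssim r^{-1}+|t|r^{-3}$ on $\Omega$. The function $u=|t|/r+3-r$ is bounded and at least $1$, and by (\ref{box})
\[
\Box u=(n-2+z)r^{-1}+(n-1-z)|t|r^{-3}\gtrsim|Ric|^2.
\]
The maximum principle gives $|R|\lesssim u$.
\end{proof}

\section{No Conical Singularities in Low Dimensions}\label{Low}

The proof has two ingredients. The function $w$ has boundedly many zeros, and the linearization of (\ref{weq}) at the cone has no positive solution near the vertex when $n\le8$. The second fact is a version of a theorem of Baras and Goldstein \cite{BG84}.

\begin{lem}\label{BG}
Let $n\le8$ and $\theta\in[0,1]$. Suppose that $u$ solves
\[
u_t=u_{\rho\rho}+\Big(\frac n\rho-\frac{\theta\rho}2\Big)u_\rho+\frac{2(n-1)}{\rho^2}u
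\]
on $(0,\rho_0)\times(-\epsilon,\epsilon)$, and that the number of sign changes of $u(\cdot,t)$ is bounded. Then $u\equiv0$.
\end{lem}

\begin{proof}
Suppose not. Among the times at which $u(\cdot,t)\not\equiv0$, pick one with the largest number of sign changes, and pick a longest sequence $\rho_1<\rho_2<\cdots$ on which $u$ is nonzero and alternates in sign. These signs persist at nearby times. By maximality, $u$ does not change sign on $(0,\rho_1]$ at those times. By the strong maximum principle, we may therefore assume that $u>0$ on $(0,\rho_1]\times I$ for an open interval $I$.

The equation is uniformly parabolic at each scale $\rho$. Applying Harnack's inequality along dyadic scales gives $|\log u|\le C|\log\rho|$ for small $\rho$, uniformly on a compact subinterval $I'\subset I$ of positive length.

Since $2(n-1)>(n-1)^2/4$, sharpness of Hardy's inequality provides $\chi\in C_c^\infty(0,1)$ with $\int(2(n-1)\rho^{-2}\chi^2-\chi_\rho^2)\rho^nd\rho>0$. Let $\chi_l=\chi(\cdot/l)$ and $d\nu=\rho^ne^{-\theta\rho^2/4}d\rho$. Integrating by parts and completing the square gives, for small $l$,
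\[
\frac d{dt}\int\chi_l^2\log u\,d\nu\ge\int\big(2(n-1)\rho^{-2}\chi_l^2-(\partial_\rho\chi_l)^2\big)d\nu\ge c\,l^{n-1}.
\]
But $\int\chi_l^2\log u\,d\nu=O(l^{n+1}|\log l|)$ on $I'$. Letting $l\to0$ gives a contradiction.
\end{proof}

\begin{proof}[Proof of theorem \ref{main}, part (1)]
Suppose that a conical singularity forms at time $T$. The function $w$ solves the linear parabolic equation (\ref{weq}) in one space variable. It tends to $+\infty$ at both poles, uniformly on compact time intervals. By Sturm's theorem \cite{A88}, its number of zeros is finite for $t>0$ and nonincreasing in $t$. In particular it is bounded for $t\ge T/2$.

In this proof let $\tau=-\log(T-t)$ and $x=\log(r/\sqrt{T-t})$. On any compact $x$-interval these are coordinates for large $\tau$, and $z\to1$ and $W\to0$ uniformly as $\tau\to\infty$. Equation (\ref{side}) becomes
\begin{equation}\label{low}
e^{2x}W_\tau=zW_{xx}+\big(n-1-\tfrac12e^{2x}\big)W_x+(n-1)\frac{e^{2W}-1}W\,W.
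\end{equation}
Choose $\tau_i\to\infty$ such that $|z-1|+|W|\le1/i$ on $[-i,0]\times[\tau_i,\infty)$, and set
\[
\Psi_i(x,\tau)=\frac{i^2}{x+i}-\frac1x+\frac1{\tau-\tau_i}.
\]
On $(-i,0)\times(\tau_i,\infty)$, the function $|W|e^{-\Psi_i}$ is not identically zero, and it tends to zero at the boundary and at infinity. Let $(x_i,\tau_i')$ be a maximum point, and put
\[
\ell_i=\frac{i^2}{(x_i+i)^2}+\frac1{x_i^2}+\frac{e^{x_i}}{\tau_i'-\tau_i}.
\]
Then $u_i=W/W(x_i,\tau_i')$ solves the linear equation (\ref{low}), and
\begin{equation}\label{wt}
|u_i|\le\exp\big(\Psi_i-\Psi_i(x_i,\tau_i')\big).
\end{equation}
Wherever the right side is locally bounded after rescaling, interior estimates give a subsequential limit. Any such limit equals $1$ at the base point and has boundedly many sign changes. After passing to a subsequence, there are two cases.

\emph{Case 1: $\ell_i$ is bounded.} Then $x_i+i\gtrsim i$, $-x_i\gtrsim1$, and $\tau_i'-\tau_i\gtrsim e^{x_i}$. Use the variables $\rho=e^{x-x_i}$ and $t'=e^{-2x_i}(\tau-\tau_i')$. The right side of (\ref{wt}) is locally bounded on $(0,1+\epsilon)\times(-\epsilon,\epsilon)$ for some $\epsilon>0$. The limit contradicts lemma \ref{BG}, with $\theta=\lim e^{2x_i}$.

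\emph{Case 2: $\ell_i\to\infty$.} Let $a_1,a_2,a_3$ be the limits of the three summands of $\ell_i$ divided by $\ell_i$. Their sum is $1$. Also $a_1a_2=0$, since one of $x_i+i$ and $-x_i$ is at least $i/2$. Use the variables $x'=\ell_i(x-x_i)$ and $t'=\ell_i^2e^{-2x_i}(\tau-\tau_i')$. The rescaled distance from the base point to each of the three edges of the domain is at least $\sqrt{\ell_i}$. Hence the domains exhaust $\mathbb R^2$, and the exponent in (\ref{wt}) converges locally uniformly to $a_0x'-a_3^2t'$, where $a_0=a_2-a_1$. Note that $\vartheta^2:=a_0^2+a_3^2>0$.

The limit $u$ solves $u_{t'}=u_{x'x'}$. So $\tilde u=ue^{-a_0x'+a_3^2t'}$ is a bounded, nonzero solution of
\[
\tilde u_{t'}=\tilde u_{x'x'}+2a_0\tilde u_{x'}+\vartheta^2\tilde u\qquad\text{on }\mathbb R^2.
\]
Its Fourier transform is supported at the two points $\pm(\vartheta,2a_0\vartheta)$. Being bounded, $\tilde u$ is a nonzero multiple of $\cos(\vartheta x'+2a_0\vartheta t'+\vartheta_0)$ for some $\vartheta_0$. This changes sign infinitely often, a contradiction.
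\end{proof}

\appendix
\section{Analytic Facts}\label{Facts}

\subsection{Asymptotics of B\"ohm's Metric}

\begin{proof}[Proof of proposition \ref{bohm}]
On $g_B$ put $u=a_s/b_s>0$, $Y=e^{-2w}$, and $Q(u)=p(p-1)u^2+2pqu+q(q-1)$. The equation $R_0-pR_1-qR_2=0$ reads $\psi_s^2Q(u)=(n-1)(pY+q)$. With $'=d/db$, (\ref{ric}) becomes
\[
u'=\frac{(Y-u)Q(u)}{pY+q},\qquad Y'=2Y(1-u).
\]
The orbit of $g_B$ issues from $(0,0)$ into the open unit square, with $Y/u\to\frac{q+1}{q-1}$. It converges to $(1,1)$, where the linearization has eigenvalues $-\gamma$ and $-\gamma_+$. By the standard asymptotics at a node, $w$ equals $1+O(\psi^{-\epsilon})$ times one of the following:
\begin{itemize}
\item a nonzero multiple of $\psi^{-\gamma}$ or of $\psi^{-\gamma_+}$, if $n\ge10$;
\item $\psi^{-4}(c_1\log\psi+c_2)$ with $(c_1,c_2)\ne0$, if $n=9$.
\end{itemize}
The same expansions hold in terms of $r=\psi e^w$, and $z=u^2\psi_s^2/Y=1+O(|w|)$. We must decide which alternative occurs.

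Let $\Theta=\frac{Y(1-u)}{u(1-Y)}$. Since $w'=u-1$, the limit of $2\Theta$ at infinity is the decay exponent of $w$. Where $\Theta>0$, substituting $Y=\Theta u/(1+(\Theta-1)u)$ gives
\[
(\log\Theta)'=\mathcal S(\Theta,u):=\frac{S_\Theta(u)}{q+(p+n(\Theta-1))u},
\]
where the denominator is positive and
\[
S_c(u)=2\big(1+(c-1)u\big)\big(q+(p+n(c-1))u\big)-(c-1)Q(u).
\]
Expanding,
\begin{align*}
S_2(u)&=q(3-q)(1-u)^2+2\big(3q-n(q-2)\big)u(1-u)+n(9-n)u^2,\\
S_3(u)&=2(8-p)\big(u(1-u)+nu^2\big)\qquad\text{if }q=2.
\end{align*}
Let $c=2$ if $q\ge3$, and $c=3$ if $q=2$. On $(0,1)$, $S_c$ vanishes identically for $(p,q)=(6,3)$ and $(8,2)$, is positive for $(7,2)$, and is negative for all other pairs with $n\ge9$.

Along the orbit, $\vartheta=\log(\Theta/c)$ solves
\begin{equation}\label{theta}
\vartheta'=E\vartheta+\mathcal S(c,u),\qquad E=\big(\mathcal S(\Theta,u)-\mathcal S(c,u)\big)/\vartheta,
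\end{equation}
where $E$ extends continuously across $\vartheta=0$. Since $\mathcal S(\Theta,0)=2-(q-1)(\Theta-1)$, the function $E$ has a negative limit as $b\to-\infty$, while $\vartheta$ stays bounded. By variation of constants from $b=-\infty$, $\Theta-c$ has the sign of $S_c$ as long as the orbit is in the square. The orbit can leave the square only across $Y=1$, where $\Theta=\infty$. So for $(p,q)\ne(7,2)$ it stays in the square, with $\Theta\le c$.

If $n\ge10$ and $(p,q)\ne(8,2)$, then $2c<\gamma_+$, so the decay exponent is $\gamma$. For $(8,2)$ we have $\Theta\equiv3$, so the exponent is $6=\gamma_+$. For $(6,3)$ we have $\Theta\equiv2$, so $w'=-4w+O(w^2)$ and $c_1=0$.

In the logarithmic case we claim that eventually $0<\Theta<2$ and $S_2(u)<0$. For $q\ge4$ this was just shown. For $(7,2)$, we have $\Theta>3$ in the square while $\Theta\to2$ at infinity, so the orbit crosses $Y=1$. After that, $Y$ increases until the orbit enters the quadrant $\{u>1,Y>1\}$, which it does with $\Theta=0$. In that quadrant $S_2(u)=2(1-u)(1+5u)<0$, so $\Theta$ stays below $2$. The orbit could leave the quadrant only where $\Theta=\infty$, and this proves the claim.

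Now take $c=2$ in (\ref{theta}), and note that $\mathcal S(\Theta,1)=2(\Theta-2)^2/\Theta$ when $n=9$. If $c_1=0$, then $\Theta-2$ and $u-1$ decay exponentially in $b$, so $E$ is integrable at $+\infty$. Since $\vartheta<0$ and $\vartheta'\le E\vartheta$, the function $\vartheta$ cannot tend to $0$. This contradiction shows that $c_1\ne0$.

Finally, $R_1=0$ says that $\phi\phi_{ss}+(p-1+q/u)z=n-1$. The coefficient of $z$ is at least $2$: this is clear for $p\ge3$, and for $p=2$ we have $u<1$. Since $z=0$ on $\Sigma$, it follows that $z\le(n-1)/2$.
\end{proof}

\subsection{The Linearized Operator}

\begin{proof}[Proof of proposition \ref{linear}]
(1) For invariant $h$,
\[
|\nabla h|^2=|h_s|^2+2pa_s^2(h_0-h_1)^2+2qb_s^2(h_0-h_2)^2.
\]
On the cone, $\langle Rm(h),h\rangle=pq(h_1-h_2)^2/s^2$. Both $|h|^2$ and $p(h_0-h_1)^2+q(h_0-h_2)^2$ are at least $\frac{pq}n(h_1-h_2)^2$. Hence on $g_B$, for large $s$,
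\[
|\nabla h|^2-2\langle Rm(h),h\rangle\ge|h_s|^2-\big(2(n-1)+C/s\big)s^{-2}|h|^2.
\]
Since $2(n-1)\le(n-1)^2/4$, the function $s^{-(n-1)/2}\sqrt{\log s}$ is a positive supersolution of the corresponding scalar operator on some interval $[s_1,\infty)$. So the quadratic form of $-L$ is nonnegative on tensors supported there.

The condition $h(s_1)=0$ has finite codimension. Under it, the form splits into the exterior part and a Dirichlet problem on a compact set. Thus $-L$ has finite index. The eigentensors decay exponentially because $Rm\to0$ at infinity.

If $Lh=\theta h$ with $\theta\ge0$ and $h$ decays, then $\Delta\dv h=\theta\dv h$. So $|\dv h|^2$ is subharmonic and decays, and $\dv h=0$.

(2) Interior estimates at scale $r$ give $\partial_t^jh=O(r^{-\gamma-\delta-2j})$, with derivatives. For large $j$, $u=\partial_t^jh$ is therefore a bounded ancient solution in $L^2$, and it lies in the spectral subspace where $L\le0$. By the spectral theorem, $\|Lu(t)\|_{L^2}\le\|u(t')\|_{L^2}/(t-t')$, which tends to $0$ as $t'\to-\infty$. So $h$ is a polynomial in $t$. Being bounded, it is static. Thus $Lh=0$, $\dv h=0$, and $h$ solves the linearized Ricci-flat equation.

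Write $h=cg_B+\nabla^2F'+h'$, where $c=h_1|_\Sigma$ and $F'$ is the radial function with $F'_{ss}=h_0-c$ and $F'_s(0)=0$. Then $h'$ also solves the linearized equation, $h_0'=0$, and $h'$ vanishes on $\Sigma$. So $h'$ gives a solution of $sX_s=\mathcal AX$ that tends to $0$ as $s\to0$. The propagator is bounded, so $h'=0$. Taking the trace gives $\Delta F'=-c(n+1)$, that is, $h=cK$.

Since $F_s/s\to1$, proposition \ref{bohm} gives $|K_2-K_1|\gtrsim r^{-\gamma}$ for large $r$ except in the fast case. So $c=0$ except in that case.

(3) Here $n=10$. Let $E_*=(0,2q/n,-2p/n)$. By proposition \ref{bohm}, $K_2-K_1=(-6c_*+o(1))r^{-6}$, and (\ref{bianchi}) gives $K_0=O(r^{-11})$. Hence $K=3c_*r^{-6}E_*+o(r^{-6})$.

On the cone $L(r^{-3}E_*)=0$, and in the coordinate $r$ the metric $g_B$ differs from the cone by $O(r^{-6})$. So $U^0=(1-\zeta(r/2))r^{-3}E_*$ satisfies $LU^0=O(r^{-11})$. Choose $c_\dagger$ so that $h=-2c_\dagger K-LU^0$ is $L^2$-orthogonal to $K$.

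We use the Fredholm alternative on asymptotically conical manifolds \cite{LM85}. For $l\in(7/2,4)$ outside a discrete set, a tensor $h=O(r^{-6})$ equals $LU^1$ for some $U^1=O(r^{-l})$, provided that $h$ is orthogonal to all elements of $\ker L$ that are $O(r^{l-9})$. By averaging and removing traces, only invariant trace-free tensors need to be considered. By (2), such kernel elements are multiples of $K$. So $U^1$ exists, and $U=U^0+U^1$ satisfies $-\frac12LU=c_\dagger K$. Since $\Delta\dv U=0$ and $U$ decays, $\dv U=0$.

Finally, Green's formula gives
\[
-2c_\dagger\int|K|^2J\,ds=\lim_{s\to\infty}J\big(\langle U_s,K\rangle-\langle U,K_s\rangle\big)=9c_*|E_*|^2\ne0.\qedhere
\]
\end{proof}

\section{Constants}\label{Constants}

Each item depends only on the items before it.
\begin{itemize}
\item $p,q$ determine $n,\gamma,D,\iota$ and the data $c_*,c_\dagger,\theta_j$ of $g_B$. The metric $\bar g$ is fixed with them.
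\item $k>\gamma/2$ determines $\beta$. Then $\sigma$ and $m$ are chosen as in (\ref{expo}), and they determine $\kappa$.
\item $\delta\le\kappa/100$ is small enough for (\ref{sizes}).
\item $\epsilon_0$ is small enough for lemmas \ref{close} and \ref{scal}.
\item $\Gamma\ge4$ is large enough for lemma \ref{barrier}.
\item $\Lambda$ is large enough for lemmas \ref{init} and \ref{improve}.
\item $\tau_0\ge e^\Lambda$ is chosen last.
\end{itemize}

\end{document}
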